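\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ep}{\epsilon}
\newcommand{\qle}{\sim_{\mathbb{Q}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{The order of growth of effective Iitaka fibrations}
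\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Combining successive minima of divisors with a Hodge theoretic estimate along the
diagonal, we bound the degrees in which the pluricanonical forms of a variety generate
their field of fractions. It follows that there is an absolute constant $C$ such that the
Iitaka fibration of every smooth projective $n$-fold of non-negative Kodaira dimension is
given by $|mK_X|$ for some $m\leq 2^{C2^n}$. Apart from the value of $C$, this is best
possible.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$ with $\kappa(X)\geq 0$.
For $m$ large and divisible, the pluricanonical map $\phi_{mK_X}$ is birationally
equivalent to the Iitaka fibration, and one would like to know how large $m$ has to be.
For varieties of general type, $m=3$ suffices for curves and $m=5$ for surfaces
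\cite{Bombieri}, and in each dimension a uniform $m$ exists by \cite{HM},
\cite{Takayama} and \cite{Tsuji}. Hacon and M\textsuperscript{c}Kernan asked for explicit
values, and conjectured that a uniform $m$ exists in every Kodaira dimension
\cite[1.5, 1.7]{HM}.

Once the fibres have positive dimension their geometry intervenes. Building on the
canonical bundle formula of \cite{FM}, Birkar and Zhang \cite{BZ} bounded $m$ in terms of
$n$, the index of the fibre and a Betti number of its canonical cover. The conjecture
itself was proved recently in \cite{OAI2}, and again in \cite{HLS}. These proofs pass
through boundedness theorems and chain conditions, and they do not say how $m$ grows with
$n$. In the other direction, Esser, Totaro and Wang \cite{ETW1}, \cite{ETW2} showed that
the growth is at least doubly exponential. We determine its order:

\begin{theorem}\label{t_main}
There is an absolute constant $C$ with the following property. Let $X$ be a smooth
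projective variety of dimension $n$ with $\kappa(X)\geq 0$, and let $b$ be the greatest
common divisor of the positive integers $m$ such that $|mK_X|\neq\emptyset$. Then
$b\leq 2^{C2^n}$, and $\phi_{mK_X}$ is birationally equivalent to the Iitaka fibration for
every multiple $m\geq 2^{C2^n}$ of $b$.
\end{theorem}

Let $m_n$ be the least integer such that, for every $X$ as in \eqref{t_main}, some
$m\leq m_n$ gives the Iitaka fibration.

\begin{corollary}\label{c_sharp}
$\log_2\log_2 m_n=n+O(1)$.
\end{corollary}

\begin{corollary}\label{c_general}
If $X$ is of general type, then $\phi_{mK_X}$ is birational for every $m\geq 2^{C2^n}$.
\end{corollary}

The method also gives the order of the constants in \cite[1.1(i), 1.8(ii)]{HLS}. Let
$T(X)\subset H^n(X,\Q)$ be the smallest Hodge substructure whose complexification contains
$H^{n,0}(X)$, and let $r(X)$ be its dimension.

\begin{corollary}\label{c_cy}
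There is an absolute constant $C$ such that $r(X)\leq 2^{C2^n}$ for every smooth
projective $n$-fold with $\kappa(X)=0$, and such that every kawamata log terminal
projective $n$-fold with $K\qle 0$ has index at most $2^{C2^n}$. Both bounds are optimal
up to the value of $C$.
\end{corollary}

We do not use the results of \cite{BZ}, \cite{OAI2} or \cite{HLS}, nor any boundedness
theorem, and a value of $C$ could be read off from the proof. We do use, in one place, the
existence of good minimal models, which is proved in the recent preprint \cite{OAI1}.
Several ideas are borrowed. Estimating transcendental cohomology along the diagonal is due
to \cite{OAI3} and \cite{Xu}, and our treatment of Hodge norms starts from
\cite[2.7]{HLS}. What we add is a bound which is \emph{linear} in the volume and has a
small constant. That a gap between successive minima gives a fibration goes back to
\cite{HK}; compare \cite{AI} and \cite[3.2]{HLS}. Wronskians are combined with \cite{CP}
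in \cite{OAI3} and \cite[\S 6]{HLS}, where a polarisation is also adjusted along a
fibration; see also \cite{CaoP}. Bounding a denominator through the degree of a cyclotomic
polynomial is the idea of \cite{FM}. Our final recursion is an analogue of the product--sum
inequalities for lattice simplices \cite{Averkov}. Exponents of size $2^n$ were obtained
for Fano varieties, by a different method, in \cite{BDY}.

Here is an outline of the proof. The total space of $K_X$ carries a natural volume form
$\omega$, and pluricanonical forms are functions on it whose poles are controlled by
$\omega$. We therefore work with a class of varieties with a volume form which is closed
under passing to general fibres. Such a variety has a natural divisor $E$, and the point
is to find a lower bound $\delta_n$ for the width of $E$, the largest multiplicity it can
acquire at a general point.

Suppose that the width is very small. Then there is a function $f$ with a pole of very high
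order compared with the vanishing of $\omega$. The monodromy of $f$ around infinity has an
eigenvalue of very high order, so that the fibres of $f$ have large transcendental
cohomology. By \S\ref{s_rank}, this forces every polarisation which dominates $E$ and has
Seshadri constant one to have large volume. On the other hand, in \S\ref{s_gaps} and
\S\ref{s_round} we construct a polarisation for which the ratios of consecutive minima are
bounded in terms of $\delta_{n-1},\delta_{n-2},\dots$. Comparing the two, up to negligible
factors,
\[
\delta_n\geq \delta_{n-2}\,\delta_{n-3}^2\,\delta_{n-4}^3\cdots,
\]
and the solution of this recursion grows like Sylvester's sequence.

The examples behind \eqref{c_sharp} have Kodaira dimension zero, and we do not claim that
\eqref{c_general} is optimal. The smooth varieties of general type in \cite{ETW1} only
require $\log_2\log_2 m$ to be about $n/2$.

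\begin{question}
Does \eqref{c_general} hold with $2^n$ replaced by $\lambda^n$, for some $\lambda<2$?
\end{question}

\begin{problem}
Decide whether $2^{-n}\log m_n$ converges, and if so find the limit.
\end{problem}

\section{Preliminaries}\label{s_pre}

\subsection{Notation and conventions}
The ground field is $\C$ and logarithms are to the base two. When dealing with a variety of
dimension $n$ we write $a\lesssim b$ if $a\leq 2^{(n+1)^c}b$, where $c$ is an absolute
constant. A product of $O(n)$ such inequalities with the same $c$ is again of this form.

We write $D\preceq D'$ if $D'-D$ is pseudo-effective. A {\bf model} of a smooth projective
variety $X$ is a birational morphism from a smooth projective variety. The morphism to $X$
is always called $\mu$, and we often omit pullbacks to higher models from the notation. If
$M$ is nef on a model and $\mu_*M\preceq D$, then $M^n\leq\vol(D)$. An {\bf approximation}
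of a big $\R$-divisor $D$ is an ample $\Q$-divisor $L$ on a model such that
\[
L\preceq\mu^*D,\qquad \vol(D)\leq 2L^n,\qquad \mu^*D\cdot L^{n-1}\leq 2L^n.
\]
Approximations exist, by Fujita's theorem and \cite[4.1]{BDPP}.

\subsection{Successive minima}
Let $x$ be a very general point of $X$. The {\bf width} $w(D)$ of a $\Q$-divisor $D$ with
$\kappa(D)\geq 0$ is the supremum of $\mult_xD'$ over all effective $D'\qle D$.

\begin{definition}
Let $D$ be a big $\Q$-divisor. Let $B_x(t)$ be the intersection of the supports of all
effective $D'\qle D$ with $\mult_xD'>t$. The {\bf successive minima} of $D$ are
\[
\ep_i(D)=\inf\{\,t\geq 0 \mid \operatorname{codim}_xB_x(t)<i\,\},\qquad 1\leq i\leq n.
\]
We put $\Pi_j(D)=\ep_1(D)\cdots\ep_j(D)$.
\end{definition}

Thus $w(D)=\ep_1(D)\geq\dots\geq\ep_n(D)>0$. The minima are homogeneous and birationally
invariant. If $\pi\colon X\to Y$ is surjective, $H$ is big on $Y$ and $\pi^*H\preceq D$,
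then $(1+t)D-\pi^*H$ is big for $t>0$, so that $\ep_i(H)\leq\ep_i(D)$ for $i\leq\dim Y$.
In particular the minima are increasing for $\preceq$, and so they extend continuously to
big $\R$-divisors.

\begin{theorem}[{\cite[\S 3]{AI}, cf. \cite[2.3]{EKL}}]\label{t_ai}
Let $D$ be a big $\Q$-divisor.
\begin{enumerate}
\item $\Pi_n(D)\leq\vol(D)\leq n!\,\Pi_n(D)$.
\item If $D$ is nef, then $\ep_n(D)$ is its Seshadri constant at $x$.
\item If $G\ni x$ is a component of $B_x(t)$ and $D'\qle D$ is effective, then
$\mult_GD'\geq\mult_xD'-t$.
\end{enumerate}
\end{theorem}

By (1), an approximation $L$ of $D$ satisfies $\ep_i(L)\leq\ep_i(D)\leq 2n!\,\ep_i(L)$.

\begin{lemma}\label{l_fibration}
Let $L$ be a nef and big $\Q$-divisor, let $j<n$, let $0<t<\ep_j(L)/3$ be rational, and let
$G\ni x$ be a subvariety of codimension $j$ contained in $B_x(t)$.
\begin{enumerate}
\item For $i\leq j$ there is a linear system in some $|mL|$ whose members have
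multiplicity at least $m\ep_i(L)/2$ along $G$ and whose base locus has codimension at
least $i$ at $x$.
\item $\Pi_j(L)\,(L^{n-j}\cdot G)\leq 2^jL^n$.
\item $G$ is the closure of a general fibre of a rational map.
\end{enumerate}
\end{lemma}
\begin{proof}
$G$ is a component of $B_x(t)$. By noetherianity $B_x(5\ep_i/6)$ is the base locus of a
single linear system, and (1) follows from (3) of \eqref{t_ai}. For (2), intersect in turn
with general members of these systems for $i=1,\dots,j$, each divided by its $m$, keeping
only the components which contain $G$. The resulting cycle has $L$-degree at most $L^n$
and contains $G$ with multiplicity at least $2^{-j}\Pi_j(L)$.

A very general point $y$ of $G$ is very general in $X$. As $\ep_j/2>t$, the case $i=j$ of
(1) shows that $B_y(t)\subset G$ near $y$. The dimensions agree, so that equality holds.
Hence for very general $y\in X$ the set $B_y(t)$ has a unique component $G_y$ through $y$.
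The sets $B_y(t)$ are the fibres of a closed subset of $X\times X$, so that
$y\mapsto [G_y]$ is a rational map to the Hilbert scheme. It is constant along $G$, and
its fibre through $y$ lies in $G_y$.
\end{proof}

\subsection{Positivity}
In the next two statements $X$ and $Y$ are smooth and projective, and $\Delta$ is a
$\Q$-divisor with simple normal crossings and coefficients in $[0,1]$.

\begin{theorem}\label{t_positive}
\begin{enumerate}
\item If $\Delta$ is reduced and $K_X+\Delta$ is pseudo-effective, then every torsion free
quotient of $\Omega^1_X(\log\Delta)$ has pseudo-effective determinant.
\item Let $\pi\colon X\to Y$ be surjective, with connected general fibre $G$, and let $H$ be
a big $\Q$-divisor on $Y$. For $m$ sufficiently divisible there is a $k>0$ such that every
product of $k$ sections of $m(K_G+\Delta|_G)$ extends to a section of
$km(K_{X/Y}+\Delta+\pi^*H)$ with poles only along divisors whose images in $Y$ have
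codimension at least two.
\item If $H$ is nef and big on $Y$ and $j=\dim Y$, then $-K_Y\preceq 2jH/\ep_j(H)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) is proved in \cite{CP}. (2) restates the weak positivity of
$\pi_*\cO_X(m(K_{X/Y}+\Delta))$, see \cite[4.13]{Campana} and \cite[\S 2.5]{HM}. If
$K_Y+tH$ is not pseudo-effective, it is negative on a covering family of curves
\cite{BDPP}. By \cite{MM} there is then a rational curve of $H$-degree less than $2j/t$
through a very general point. This gives (3).
\end{proof}

\begin{theorem}[{\cite[11.1]{OAI1}}]\label{t_gmm}
If $K_X+\Delta$ is pseudo-effective, then $(X,\Delta)$ has a good minimal model.
\end{theorem}

Running a minimal model program with scaling, we may take the map to the good minimal model
to be a birational contraction.

\subsection{Volume forms}
Let $U$ be a smooth variety with a nowhere vanishing form $\omega$ of top degree. For a
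divisorial valuation $v$ of $\C(U)$, with value group $\mathbb{Z}$, put
$A(v)=1+\ord_v\omega$. Let $\cR_m$ be the space of regular functions $f$ on $U$ such that
$v(f)\geq -m\max(A(v),0)$ for all $v$, and let $\cR=\bigcup\cR_m$.

\begin{definition}\label{d_admissible}
$(U,\omega)$ is {\bf admissible} if there are an integer $k>0$ and a regular function
$g\neq 0$ on $U$ such that $v(g)\geq -kA(v)$ for all $v$, and $v(g)>0$ whenever
$A(v)\leq 0$.
\end{definition}

For example, if $\omega$ is holomorphic on a compactification we may take $g=1$. Let $X$ be
a smooth projective compactification whose boundary $N=\sum N_i$ has simple normal
crossings, and put
\[
E=\sum\max(A(N_i),0)N_i,\qquad E^-=\sum\max(-A(N_i),0)N_i.
\]
Then $K_X+N\sim E-E^-$. Blowing up strata, we may make $E$ and $E^-$ disjoint, and we then
say that $(X,N)$ is {\bf good}.

\begin{lemma}\label{l_forms}
Let $(X,N)$ be a good compactification of an admissible $(U,\omega)$.
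\begin{enumerate}
\item $\cR_m=H^0(X,mE)$, and $v(E)=0$ whenever $A(v)\leq 0$.
\item $0\preceq K_X+N\preceq E$ and $N\preceq 2kE$.
\item Non-empty open subsets of $U$ are admissible. If $G$ is a connected general fibre of
a morphism from $X$, then $G\cap U$ with the induced form is admissible, with good
compactification $(G,N|_G)$ and divisor $E|_G$.
\item After blowing up inside $N$, there is a semiample $\Q$-divisor $M$ such that
$\kappa(E-M)\geq 0$ and $\kappa(M-E^-)\geq 0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $A(v)=a(v)+v(E)-v(E^-)$, where $a(v)\geq 0$ is the log discrepancy for $(X,N)$, and
at most one of $v(E)$, $v(E^-)$ is non-zero. So $v(E)\leq\max(A(v),0)$, whence (1). We have
$\dv g+k(E-E^-)\geq 0$ and $\dv g+2kE\geq N$, whence (2). If $A(v)\leq 0$, then either
$v(E^-)>0$, or $v$ is monomial in components with $A(N_i)=0$. It follows that the
conditions of \eqref{d_admissible} need only be checked on the $N_i$, which gives (3). For
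(4), resolve the base locus of $|kE|$, which lies in $E$, and let $kM$ be the moving part.
The fixed part is disjoint from $E^-$, and $\dv g+kE\geq kE^-$.
\end{proof}

\begin{definition}
The {\bf width} of $(U,\omega)$ is $w(E)$. Let $\delta_n$ be the infimum of
$\min(1,w(E))$ over all admissible $(U,\omega)$ of dimension $n$ with $\cR\neq\C$.
\end{definition}

Clearly $\delta_1=1$.

\section{Bounding transcendental cohomology}\label{s_rank}

The Hodge structure $T=T(X)$ is a birational invariant. By minimality it is killed by cup
product with any divisor class, and by pullback along any morphism from a smooth projective
variety which is not dominant. For a disjoint union we add the ranks. In this section we
prove:

\begin{theorem}\label{t_rank}
Let $X$ be a smooth projective variety with $K_X$ pseudo-effective, and let $L$ be a
semiample and big $\Q$-divisor with $\ep_n(L)\geq 1$. Then $r(X)\lesssim\vol(K_X+L)$.
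\end{theorem}

This is clear for curves, so let $n\geq 2$. Put $V=\vol(K_X+L)\geq 1$. By \cite{BCHM},
after passing to a model we have $K_X+L\qle P+P'$, where $P$ is semiample and $P'\geq 0$ is
exceptional over the ample model. Thus
\[
P^n=V,\qquad K_X\cdot P^{n-1}\leq V,\qquad \ep_n(P)\geq 1.
\]
Subscripts $1$ and $2$ denote pullback to $X\times X$, and $\Delta$ is the diagonal. Call a
closed subset of $X\times X$ {\bf vertical} if none of its components dominates both
factors.

\begin{lemma}\label{l_system}
There are integers $1\leq a_1,a_2\lesssim 1$ and a linear system in some $|mA|$, where
$A=a_1P_1+a_2P_2$, such that
\begin{enumerate}
\item its members have multiplicity at least $m$ along $\Delta$,
\item its base locus is the union of $\Delta$ and a vertical set, and
\item its moving part $mM$ on a resolution satisfies $A^{2n}-M^{2n}\lesssim V$.
\end{enumerate}
\end{lemma}
\begin{proof}
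Put $\alpha=n+1$ and $b=n+2$, and pick an integer $a\lesssim 1$ with
$\alpha^n(a+b+\alpha)^n<(\alpha^n+1)a^n$. Let $A_0=aP_1+bP_2$ and let
$S_m\subset H^0(mA_0)$ consist of the sections vanishing to order $\alpha m$ along
$\Delta$. Throughout $m$ is large and divisible.

For $H$ very ample and $\cF$ torsion free of rank $\rho$, \cite[3.3]{Langer} gives
\[
h^0(\cF)\leq \rho H^n\binom{\mu_{\max}(\cF)/H^n+\log\rho+n}{n}
\]
if $\mu_{\max}(\cF)\geq 0$. By (1) of \eqref{t_positive},
$\mu_{\max}(\operatorname{Sym}^k\Omega^1_X)\leq kK_X\cdot H^{n-1}$. Letting first $m$ tend to
infinity and then the ray of $H$ tend to that of $P$, we get
\[
\begin{aligned}
\operatorname{codim}S_m&\leq\sum_{k<\alpha m}h^0\bigl(\operatorname{Sym}^k\Omega^1_X(m(a+b)P)\bigr)\\
&\leq\bigl(\alpha^n(a+b+\alpha)^nV+o(1)\bigr)\frac{m^{2n}}{n!^2}.
\end{aligned}
\tag{$*$}
\]
As $b^n>\alpha^n+1$, the $S_m$ are the sections of a big divisor on the blow up of
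$\Delta$. By Fujita's theorem and $(*)$, the moving part $mM_0$ of $S_m$ satisfies
$A_0^{2n}-M_0^{2n}\lesssim V$.

\begin{claim}
If $x\neq y$ are each very general in $X$, then for $m$ large some element of $S_m$ has
order less than $m$ at $(x,y)$.
\end{claim}
\begin{proof}[Proof of Claim]
Let $\Sigma\subset H^0(mbP)$ be a complement to the restriction of $S_m$ to
$\{x\}\times X$. It remains a complement for general $x$, so that
$H^0(maP)\otimes\Sigma$ meets $S_m$ trivially. By $(*)$ and the choice of $a$,
\[
\limsup n!\,m^{-n}\dim\Sigma<\alpha^n+1.
\]
If the claim failed, the restricted sections would vanish to order $\alpha m$ at $x$ and $m$
at $y$. On the blow up of these points $bP-\alpha E_x-E_y$ is nef, since
$\ep_n(P)\geq 1$. So this imposes $(\alpha^n+1+o(1))m^n/n!$ conditions, a contradiction.
\end{proof}

Let $m\Theta$ be the sum of a general member of $S_m$ and a general member of
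$|m(L_1+L_2)|$. The multiplier ideal of $\Theta$ is the asymptotic multiplier ideal of
$S_\bullet$. By the claim and \cite[9.5.13]{Lazarsfeld}, $(X\times X,\Theta)$ is kawamata
log terminal on an open set $O$ whose complement is the union of $\Delta$ and a vertical
set.

It remains to remove the unwanted base points. Take a log resolution $W_0$ of $\Theta$ and
of $S_m$ which dominates the blow up of $\Delta$, and let $s>0$ be small. Let $\Gamma_0$ be
the strict transform of $\Theta$, with its coefficients truncated at $1-s$, plus $1-s$ times
the reduced exceptional divisor. Then $\Gamma_0\succeq M_0+L_1+L_2$, so that
$K_{W_0}+\Gamma_0$ is big and
\[
\vol(K_{W_0}+\Gamma_0)\geq (M_0+P_1+P_2)^{2n}.
\]
Put $A=A_0+P_1+P_2$. The numbers $(A_0-M_0)\cdot A_0^i\cdot M_0^{2n-1-i}$ are non-negative,
their sum is $\lesssim V$, and $A_0-P_1-P_2$ is nef. Hence
$A^{2n}-(M_0+P_1+P_2)^{2n}\lesssim V$.

Sections of $m(K_{W_0}+\Gamma_0)$ are sections of $m(K_{X\times X}+\Theta)$, that is, of
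$m(A+P'_1+P'_2)$, and so of $mA$. This is our linear system, for a new large and divisible
$m$. It satisfies (3). It satisfies (1), as the exceptional divisor of the blow up of
$\Delta$ has coefficient at least two in the crepant pullback of $\Theta$ and less than one
in $\Gamma_0$.

Let $(W,\Gamma)$ be a minimal model of $(W_0,\Gamma_0)$ over $X\times X$. As $s$ is small,
$W\to X\times X$ is small over $O$, hence an isomorphism there. The pair $(W,\Gamma)$ is
kawamata log terminal and $K_W+\Gamma$ is big, so that every component of its augmented base
locus is uniruled \cite[Theorem A]{BBP}. Since $X$ is not uniruled, a uniruled subvariety of
$X\times X$ is vertical. This gives (2).
\end{proof}

We use two standard facts about a compact K\"ahler manifold $(Y,\omega)$ of dimension $N$.
Here $\|\cdot\|$ is the $L^2$ norm of the harmonic representative. If $\gamma$ is a real
harmonic $(1,1)$-form, then $\tr\gamma$ is constant and
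\[
\|\gamma\|^2=\int(\tr\gamma)^2-\frac{\gamma^2\cdot\omega^{N-2}}{(N-2)!},\qquad
\int(\tr\gamma)^2=\frac{N(\gamma\cdot\omega^{N-1})^2}{(N-1)!\,\omega^N}.\tag{H1}
\]
If $N=2n$ and $u$ is a real $(n,n)$-class, then
\[
\|u\|^2\leq |u^2|+\|\omega\cup u\|^2.\tag{H2}
\]
Indeed, if $u_0$ is the primitive part and $u_1=u-u_0$, then
$\|u_0\|^2=|u_0^2|\leq|u^2|+\|u_1\|^2$, while $\|\omega\cup u\|^2\geq 2\|u_1\|^2$.

\begin{proof}[Proof of \eqref{t_rank}]
Let $Y\to X\times X$ resolve the system of \eqref{l_system}, and be an isomorphism outside
its base locus. Write $M=A-e$, where $e\geq 0$. Perturbing $A$ by an ample class from each
factor and $e$ by an exceptional divisor, we may assume that $M$ is ample and that
$A=\eta+\eta'$, where $\eta$ and $\eta'$ are pulled back from K\"ahler forms on the two
factors, with top self-intersections $V_1$ and $V_2$. Thus $V\leq V_i\lesssim V$. Let $\omega$
be a K\"ahler form in the class $A+M=2A-e$ and let $\Phi$ be a general fibre of the first
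projection, so that $\eta^n=V_1[\Phi]$ and $\omega^n\cdot\Phi\geq V$.

Expanding $A^{2n}-M^{2n}$, we see that the intersection of $e$ with any monomial in
$\omega$, $A$, $\eta$ is $\lesssim V$. The same holds in absolute value for
$e^2=e\cdot(2A-\omega)$. Put
\[
e_0=e-c\,\omega,\qquad\text{where}\qquad
c=\frac{e\cdot\omega^{n-1}\cdot\Phi}{\omega^n\cdot\Phi}\lesssim\frac 1V.
\]
Then $e_0|_\Phi$ is primitive, and the intersections of $e_0$ and of $e_0^2$ with monomials in
$\omega$ and $\eta$ are $\lesssim V$ in absolute value.

Let $e_\Delta$ be the part of $e$ whose components map onto $\Delta$, and put
$\nu=e_\Delta\cdot\omega^{n-1}\cdot\Phi$. On $\Phi$, the divisor $e_\Delta$ lies over one
smooth point of $X$, is disjoint from the rest of $e$, is relatively anti-nef, and dominates
the pullback of the maximal ideal. So $\nu=-(-e_\Delta)^n\cdot\Phi\geq 1$, and also
$\nu\lesssim V/V_1\leq 1$.

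Let $r=r(X)$ and let $u\in H^{n,n}(Y)$ be the pullback of the component of $[\Delta]$ in
$T\otimes T$. We have $u^2=\pm r$ and $A\cup u=\eta\cup u=0$. The class $u$ vanishes on
divisors with vertical image, and its restriction to $\Delta$ has degree $\pm r$. Therefore
\[
-\omega\cup u=e\cup u=\pm r\,e_\Delta\cup[\Phi].
\]
If $z=e_0\cup\omega^{n-1}$, it follows that $|z\cdot u|=(1+c)\nu r\geq r$. We estimate the
norms of $u$ and $z$ for the metric $\omega_R=\omega+R\eta$, where $R\geq 1$.

\begin{claim}
$\|u\|^2\lesssim r+r^2/(VR^n)$ and $\|z\|^2\lesssim VR^{n-1}$.
\end{claim}
\begin{proof}[Proof of Claim]
Where the first projection is smooth, split the tangent space into the tangent space of the
fibre and its $\omega_R$-orthogonal complement. On the latter $R\eta$ has eigenvalues
$b_1,\dots,b_n\in(0,1)$, and $\omega$ has eigenvalues $1-b_i$. Put $p=\prod b_i$. Then
\[
p\,\frac{\omega_R^{2n}}{(2n)!}=\frac{(R\eta)^n}{n!}\wedge\frac{\omega^n}{n!}.
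\]
Write $\gamma_v$ for the component of a form $\gamma$ along the fibres. By Fubini,
\[
\int_Yp\,|\gamma_v|^2=\frac{R^nV_1}{n!}\cdot\bigl(\text{the mean over $\Phi$ of }
\textstyle\int_\Phi|\gamma_v|^2\bigr).\tag{$**$}
\]

By (H1) on $\Phi$, $\|e_\Delta|_\Phi\|^2\lesssim\nu+\nu^2\lesssim 1$. Let $\gamma$ be a
harmonic $(2n-2)$-form on $Y$. Applying Cauchy--Schwarz on each fibre, and then $(**)$,
\[
|e_\Delta\cdot\Phi\cdot\gamma|^2\lesssim\|\gamma\|^2/(VR^n).
\]
By duality $\|e_\Delta\cup[\Phi]\|^2\lesssim 1/(VR^n)$, and the first bound follows from (H2).

Now let $\gamma$ be the harmonic representative of $e_0$, and expand (H1) in powers of $R$.
As $e_0|_\Phi$ is primitive, $|e_0\cdot\omega_R^{2n-1}|\lesssim VR^{n-1}$, while
$\omega_R^{2n}\geq V^2R^n$. Hence $\int(\tr\gamma)^2\lesssim R^{n-2}$. The term of degree $n$
in $-e_0^2\cdot\omega_R^{2n-2}/(2n-2)!$ is $R^nV_1\|e_0|_\Phi\|^2/n!$, by (H1) on $\Phi$, and
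the other terms are $\lesssim VR^{n-1}$. Since harmonic forms minimise the norm, $(**)$ shows
that the term of degree $n$ is at most $\int p|\gamma_v|^2$. Thus
\[
\int\bigl(|\gamma-\gamma_v|^2+(1-p)|\gamma_v|^2\bigr)
=\|\gamma\|^2-\int p|\gamma_v|^2\lesssim VR^{n-1}.
\]
The form $\gamma\wedge\omega^{n-1}$ represents $z$. Pointwise
$|\omega-\omega_v|\lesssim 1-p$, and
\[
|\gamma_v\wedge\omega_v^{n-1}|=(n-1)!\,|\tr\gamma_v|\lesssim|\tr\gamma|+|\gamma-\gamma_v|.
\]
Hence
$|\gamma\wedge\omega^{n-1}|^2\lesssim(\tr\gamma)^2+|\gamma-\gamma_v|^2+(1-p)|\gamma_v|^2$,
and the second bound follows by integration.
\end{proof}

So there is a constant $1\leq C_1\lesssim 1$, independent of $R$, such that
\[
r^2\leq\|z\|^2\|u\|^2\leq C_1\bigl(VR^{n-1}r+r^2/R\bigr).
\]
Taking $R=2C_1$ we get $r\leq(2C_1)^nV$.
\end{proof}

\section{Gaps between successive minima}\label{s_gaps}

From now until the end of \S\ref{s_width}, $(U,\omega)$ is admissible of dimension
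$n\geq 2$, and $(X,N)$ is a good compactification, with $E$, $E^-$ and $M$ as in
\eqref{l_forms}.

\begin{proposition}\label{p_gap}
There is a constant $c_n\gtrsim 1$ with the following property. Let $D\succeq E$ be a big
$\R$-divisor with $\ep_j(D)\geq 1$ and $\ep_{j+1}(D)\leq c_n$. Then there are a model $X'$,
a morphism $\pi\colon X'\to Y$ onto a smooth projective variety of dimension $j$, with
connected general fibre $G$, and a nef and big $\Q$-divisor $H$ on $Y$, such that:
\begin{enumerate}
\item $\ep_j(H)\gtrsim 1$, $H^j\gtrsim\Pi_j(D)$ and $\mu_*\pi^*H\preceq 4D$.
\item If $M'$ is a nef $\Q$-divisor on a model of $X'$, with $\kappa(M')\geq 0$ and
$\mu_*M'\preceq D$, then $w(M'|_G)\lesssim\ep_{j+1}(D)$.
\item Let $N^+\preceq D$ be a reduced divisor on $X$, possibly zero. Let $U'\subset X'$ be the
complement of $\mu^{-1}(N\cup N^+)$ and of the exceptional locus of $\mu$. Then the width of
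$G\cap U'$ is $\lesssim\ep_{j+1}(D)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $L$ be an approximation of $D$, on a model $X_1$, and put $e=n-j$. For $c_n$ small,
\eqref{l_fibration} applies to $L$ with some $t>\ep_{j+1}(L)$. Let $Y$ resolve the image of
the resulting map to the Hilbert scheme of $X_1$ and let $\Gamma\to Y$ be the universal
family. It is flat, and $\Gamma\to X_1$ is birational. Let $X'$ be a resolution of $\Gamma$ on
which the union $N'$ of $\mu^{-1}(N)$ and the exceptional locus has simple normal crossings.
By flatness, every divisor on a model of $X'$ whose image in $Y$ has codimension at least two
is $\mu$-exceptional.

Restricting divisors to $G$ shows that $\ep_i(L|_G)\geq\ep_{j+i}(L)$. By \eqref{t_ai} and (2)
of \eqref{l_fibration}, $L^e\cdot G\lesssim\prod_{i>j}\ep_i(L)$. Applying \eqref{t_ai} on $G$,
\[
w:=w(L|_G)\lesssim\ep_{j+1}(D).
\]
Define the nef class
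\[
H=\frac{\pi_*(L^{e+1})}{(e+1)\,L^e\cdot G}.
\]
Let $B$ be a curve through $y=\pi(G)$. The cycle $\Gamma_B$ has multiplicity $\mult_yB$ along
$G$. Intersecting its components through $G$ with a divisor from (1) of
\eqref{l_fibration}, for $i=j$, gives
\[
L^{e+1}\cdot\Gamma_B\geq\tfrac12\ep_j(L)\,\mult_yB\,(L^e\cdot G).
\]
So $H$ is big and $\ep_j(H)\gtrsim 1$. The sequence $s_i=L^{e+i}\cdot\pi^*H^{j-i}$ is log
concave and $s_1=(e+1)s_0$. Hence $L^n\leq(e+1)^jH^j(L^e\cdot G)$, and (2) of
\eqref{l_fibration} gives $H^j\gtrsim\Pi_j(D)$.

To compare $H$ with $D$ we use a Wronskian. Let $\cT$ be the kernel of
$T_{X'}(-\log N')\to\pi^*T_Y$. Then $\det\cT^*\preceq K_{X'/Y}+N'$, and in codimension one
$\cT^*$ is a quotient of $\Omega^1_{X'}(\log N')$. As $K_{X'}+N'$ is pseudo-effective, (1) of
\eqref{t_positive} shows that, for every movable curve class $\alpha$,
\[
\mu_{\max}^\alpha(\cT^*)\leq(K_{X'/Y}+N')\cdot\alpha,
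\]
and that the right hand side is non-negative. For $m$ large and divisible let $\cE$ be the
direct image on $Y$ of $\cO_\Gamma(mL)$, a vector bundle of rank $\rho$, say. Filter
$\pi^*\cE$ by the saturated subsheaves $\cF^k$ which, at a general point, consist of the
sections on the fibre vanishing to order at least $k$ at that point. Then $\cF^k=0$ for
$k>mw$, and $\cF^0/\cF^1\subset\cO_{X'}(mL)$. Differentiation along $\cT$ embeds
$\cF^{k+1}/\cF^{k+2}$ in $(\cF^k/\cF^{k+1})\otimes\cT^*$, in codimension one. Since
$\mu^\alpha_{\max}$ is additive for tensor products \cite{GKP},
\[
\pi^*c_1(\cE)\cdot\alpha\leq\rho m\bigl(L+w(K_{X'/Y}+N')\bigr)\cdot\alpha.
\]
By Riemann--Roch $c_1(\cE)/\rho m$ tends to $H$. So
$\pi^*H\preceq L+w(K_{X'/Y}+N')$, by \cite{BDPP}. Push this forward to $X$, and use
$K_X+N\preceq D$ and (3) of \eqref{t_positive}:
\[
\mu_*\pi^*H\preceq(1+w)D+\frac{2jw}{\ep_j(H)}\,\mu_*\pi^*H.
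\]
For $c_n$ small we have $w\leq 1$ and $2jw/\ep_j(H)\leq 1/2$. This proves (1).

For (2), the nef divisor $L+M'+\pi^*H$ has pushforward $\preceq 6D$. Thus
$H^j\,((L+M')^e\cdot G)\leq 6^n\vol(D)$, so that
$(L+M')^e\cdot G\lesssim\prod_{i>j}\ep_i(D)$. As $\ep_i((L+M')|_G)\geq\ep_{j+i}(L)$ for
$i\geq 2$, it follows that $w((L+M')|_G)\lesssim\ep_{j+1}(D)$.

For (3), blow up $X'$ outside $U'$ to get a good compactification $(X',N')$ of $U'$, with
divisors $E'$ and $E'^-$. We have $E'^-\leq\mu^*E^-$, so that
\[
\kappa(K_{X'}+N'+\mu^*M-E')\geq 0.
\]
Let $\Delta'$ be the sum of $N'$ and a general effective divisor $\qle\mu^*M$. If
$0<\theta<w(E'|_G)$, then some member of some $|m(K_G+\Delta'|_G)|$ has multiplicity at least
$m\theta$ at a very general point. By (2) of \eqref{t_positive} a power of its equation
extends. Let $kmM'$ be the moving part of the linear system of extensions, on a model. Then
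$w(M'|_G)\geq\theta$. The poles of the extensions are $\mu$-exceptional, so that
\[
\mu_*M'\preceq K_X+N+N^++M+\mu_*\pi^*(H-K_Y)\preceq C_1D,
\]
where $C_1\lesssim 1$. Now apply (2) to $M'/C_1$.
\end{proof}

\section{Closing the gaps}\label{s_round}

In this section we assume that $\delta_k>0$ for $k<n$. We show that a small minimum can be
raised with little effect on the larger ones.

\begin{theorem}\label{t_round}
Let $D\succeq E$ be a big $\R$-divisor with $\ep_j(D)\geq 1\geq\ep_{j+1}(D)$. Then there is a
$D'\succeq D$ such that
\[
\delta_{n-j}\lesssim\ep_{j+1}(D')\leq 1\qquad\text{and}\qquad\Pi_j(D')\lesssim\Pi_j(D).
\]
\end{theorem}
\begin{proof}
Let $\theta=c\,\delta_{n-j}$, where $c\gtrsim 1$ is small compared with the constants of
\eqref{p_gap}. We may assume that $\ep_{j+1}(D)<\theta$. Let $\pi$ and $H$ be given by
\eqref{p_gap}, and let $\Lambda\subset N^1(X)_{\R}$ be spanned by the prime divisors which do
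not dominate $Y$.

Let $L$ be an approximation of $D$, and let $\alpha$ be the sum of $\mu_*(L^{n-1})/L^n$ and a
small multiple of a complete intersection curve, so that $D\cdot\alpha\leq 3$. As $\alpha$ is
positive on non-zero pseudo-effective classes, we may pick a pseudo-effective class
$Q\in D+\Lambda$ which minimises $Q\cdot\alpha$. Put $D_s=D+sQ$ for $s\geq 0$. If
$F\in\Lambda$ and $F\preceq D_s$, then $(D_s-F)/(s+1)$ is a pseudo-effective class in
$D+\Lambda$. By minimality
\[
F\cdot\alpha\leq D\cdot\alpha-Q\cdot\alpha\leq 3.
\]

\begin{claim}
If $\ep_{j+1}(D_s)\leq\theta$, then the fibration which \eqref{p_gap} attaches to $D_s$ is
birational to $\pi$, and $\Pi_j(D_s)\lesssim\Pi_j(D)$.
\end{claim}
\begin{proof}[Proof of Claim]
Let $\pi_s$, $G_s$, $H_s$ be attached to $D_s$. If $G_s$ were not contracted by $\pi$, then
$w(\pi^*H|_{G_s})\geq\ep_j(H)\gtrsim 1$. As $\mu_*\pi^*H\preceq 4D_s$, this contradicts (2) of
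\eqref{p_gap}. The fibres have the same dimension, so the fibrations agree.

Hence $\mu_*\pi_s^*H_s$ lies in $\Lambda$, and its degree on $\alpha$ is at most $12$. By the
negativity lemma $\pi_s^*H_s\cdot L^{n-1}\leq 12L^n$, and so $\pi_s^*H_s\preceq 12nL$, by
\cite[2.2.15]{Lazarsfeld}. Therefore $\ep_i(H_s)\leq 12n\,\ep_i(D)$ for $i\leq j$, and
$\Pi_j(D_s)\lesssim H_s^j\lesssim\Pi_j(D)$.
\end{proof}

If $\ep_{j+1}(D_s)=\theta$ for some $s$, we take $D'=D_s$. Otherwise, by continuity,
$\ep_{j+1}(D_s)<\theta$ for all $s$, and $\vol(D_s)$ is bounded. Let $Q=P_\sigma+N_\sigma$ be
the divisorial Zariski decomposition \cite[III.1]{Nakayama} and let $A\preceq D$ be ample. As
$P_\sigma$ is a limit of pushforwards of nef classes,
\[
\vol(D_s)\geq\vol(A+sP_\sigma)\geq ns\,A^{n-1}\cdot P_\sigma.
\]
So $P_\sigma\equiv 0$, and $Q$ is the class of the effective divisor $N_\sigma$. Let $N^+$ be
its support. For $s$ large, $N^+\preceq D_s$. We apply (3) of \eqref{p_gap} to $D_s$ and
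$N^+$.

Since $D-Q\in\Lambda$, the big class $\mu^*D|_G$ is represented by a divisor supported on the
complement of $U'$. By (2) and (3) of \eqref{l_forms}, $G\cap U'$ is admissible and its
divisor $E$ is big. Thus $\delta_{n-j}\lesssim\ep_{j+1}(D_s)<c\,\delta_{n-j}$, which
contradicts the choice of $c$.
\end{proof}

\begin{corollary}\label{c_round}
Let $1\leq j\leq n$ and let $D\succeq E$ be big, with $\ep_j(D)\geq 1$, and with
$\ep_{j+1}(D)\leq 1$ if $j<n$. Then there are numbers
$1\leq\lambda_i\lesssim 1/\delta_{n-i}$, for $j\leq i<n$, and a divisor
$D^+\succeq(\prod\lambda_i)D$, such that
\[
\ep_n(D^+)\geq 1\qquad\text{and}\qquad
\vol(D^+)\lesssim\Pi_j(D)\prod_{i=j}^{n-1}\lambda_i^i.
\]
\end{corollary}
\begin{proof}
If $j=n$, take $D^+=D$. Otherwise let $D'$ be given by \eqref{t_round} and put
$\lambda_j=1/\ep_{j+1}(D')$. Then $\ep_{j+1}(\lambda_jD')=1$ and
$\Pi_{j+1}(\lambda_jD')\lesssim\lambda_j^j\Pi_j(D)$. Repeat with $\lambda_jD'$ and $j+1$.
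\end{proof}

\section{Bounding the width}\label{s_width}

\begin{theorem}\label{t_width}
There is an absolute constant $C$ such that $\delta_n\geq 2^{-C2^n}$, and such that for every
admissible $(U,\omega)$ of dimension $n\geq 2$ the field of fractions of $\cR$ is generated by
$\cR_m$, for some $m\leq 2^{C2^n}$.
\end{theorem}

We argue by induction, so that $\delta_k>0$ for $k<n$. Let $\Delta$ be the sum of $N$ and a
general effective divisor $\qle M$. Then $K_X+\Delta\qle E-E^-+M$, so that
\[
\kappa(K_X+\Delta-E)\geq 0\qquad\text{and}\qquad\kappa(2E-K_X-\Delta)\geq 0.
\]
By \eqref{t_gmm} there are a model $X'$, a birational morphism $q$ from $X'$ to a good minimal
model of $(X,\Delta)$, and a morphism $h\colon X'\to Z$ with connected general fibre $\Phi$,
such that
\[
\mu^*(K_X+\Delta)\qle h^*P+P'.
\]
Here $Z$ is smooth, $P$ is nef and big, and $P'\geq 0$ is $q$-exceptional. The field of
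fractions of $\cR$ is $\C(Z)$. Put $d=\dim Z$ and $\ep_i=\ep_i(P)$. If $d\geq 1$, then
$w(E)\geq\ep_1/2$.

Fix an ample divisor $A$ on the minimal model and put $D_t=K_X+\Delta+t\mu_*q^*A$, for small
rational $t>0$. Then $D_t\succeq E$, and its multiples have the same sections as those of the
nef and big divisor $L_t=h^*P+tq^*A$.

\begin{lemma}\label{l_minima}
Suppose that $d\geq 1$.
\begin{enumerate}
\item For $t$ small, $\ep_i\leq\ep_i(D_t)\lesssim\ep_i$ for $i\leq d$. If $d<n$, then
$\ep_{d+1}(D_t)$ tends to zero with $t$.
\item $\ep_{j+1}\gtrsim\delta_{n-j}\min(1,\ep_j)$ for $1\leq j<d$.
\item If $m\ep_d>4d$, then the functions $\sigma/\omega$, for $\sigma\in H^0(K_X+mE)$, generate
$\C(Z)$. For every $m\geq 0$ these functions belong to $\cR_{m+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The first inequality is clear, and so is the case $d=n$. If $d<n$, a divisor $\qle L_t$
with multiplicity more than $tw(q^*A|_\Phi)$ at $x$ contains the fibre through $x$. So
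$\ep_{d+1}(D_t)\to 0$, and by (2) of \eqref{l_fibration},
\[
\Pi_d(D_t)\leq\frac{2^dL_t^n}{L_t^{n-d}\cdot\Phi}\longrightarrow 2^d\binom ndP^d
\lesssim\ep_1\cdots\ep_d.
\]

(2) Put $D=D_t/\min(1,\ep_j)$. If $\ep_{j+1}(D)>c_n$ we are done by (1). Otherwise apply
\eqref{p_gap} with $N^+=0$. As $\dim G>\dim\Phi$, some element of $\cR$ is not constant on
$G$. Hence $G\cap U'$ has width at least $\delta_{n-j}$, and
$\ep_{j+1}(D)\gtrsim\delta_{n-j}$.

(3) The last statement holds because $\dv\omega\leq E$. Write $2\mu^*E\qle h^*P+2B$, where
$B\geq 0$; we may assume that $B$ has simple normal crossings. As
$\kappa(\mu^*E|_\Phi)=0$, we have $B|_\Phi=\mu^*E|_\Phi$. The function $g$ of
\eqref{d_admissible} lies in $\C(Z)$, so that no valuation with $A(v)\leq 0$ dominates $Z$.
Hence $\omega$ induces a holomorphic form on $\Phi$, and
\[
\cF=h_*\cO_{X'}(K_{X'}+m\mu^*E-\lfloor mB\rfloor)\neq 0.
\]
Note that $m\mu^*E-\lfloor mB\rfloor\qle\{mB\}+\frac m2h^*P$. Blow up two very general points
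of $Z$, with exceptional divisors $F_1$ and $F_2$, and make the corresponding base change. The
divisor $\frac m2P-d(F_1+F_2)$ is nef and big. By Koll\'ar's vanishing theorem
\cite[10.15]{Kollar}, $H^1(\cF(-F_1-F_2))=0$. So the sections of $\cF$ separate the two points.
\end{proof}

The link between small width and large cohomology is the following form of a well known
property of log canonical thresholds.

\begin{lemma}\label{l_monodromy}
Let $W$ be a smooth projective $n$-fold, let $f\colon W\to\mathbb{P}^1$ be surjective, with very
general fibre $F$, and let $\omega\neq 0$ be a rational $n$-form which is regular outside
$f^{-1}(0)$. Suppose that $v(f)\leq -mA(v)<0$ for some $v$ and some integer $m\geq 1$. Then
$r(F)\geq m/(1+\log m)$.
\end{lemma}
\begin{proof}
Put $t=1/f$ and let $\gamma$ be the minimum of $A(v)/v(t)$ over the $v$ with $v(t)>0$. It is
computed on a log resolution, it is rational, and $0<\gamma\leq 1/m$. So its denominator $l$ is
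at least $m$. Moreover $\gamma$ is the supremum of the $s$ for which
$|t|^{-2s}|\omega|^2$ is integrable near $t=0$.

There are only countably many rational subspaces of $H^{n-1}(F,\Q)$. So over the universal cover
of the set of regular values, one subspace of dimension at most $r(F)$ contains
$H^{n-1,0}(F_t)$ after complexification for uncountably many $t$, hence for all $t$.
Intersecting its translates under monodromy gives a rational local system $\mathbb{T}$, of
rank at most $r(F)$, whose flat bundle contains $\tau=\omega/(dt/t)$.

By the norm estimates of \cite{Schmid}, the Hodge norm of $\tau$ is $|t|^\beta$ up to powers of
$|\log|t||$, where $e^{\pm 2\pi i\beta}$ is an eigenvalue of the monodromy of $\mathbb{T}$
around $t=0$. Integrating along the fibres, we see that $\beta=\gamma$. Hence the $l$th
cyclotomic polynomial has degree at most $r(F)$. This degree is at least $l/(1+\log l)$.
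\end{proof}

\begin{proposition}\label{p_recursion}
If $d\geq 1$ and $\ep_1<1/2$, then
\[
\frac 1{\ep_1}\lesssim\log(1/\ep_d)\prod_{i=2}^{n-1}\delta_{n-i}^{-(i-1)}.
\]
\end{proposition}
\begin{proof}
Let $m\geq 0$ be the least integer such that $d$ of the functions $\sigma/\omega$, for
$\sigma\in H^0(K_X+mE)$, are algebraically independent. Their poles are bounded by an effective
divisor $\qle(m+1)P$ on $Z$, and their level sets cut out a general point. So
$(m+1)\ep_d\geq 1$. Together with (3) of \eqref{l_minima}, this gives
\[
1<\frac 1{2\ep_d}\leq m\lesssim\frac 1{\ep_d}.
\]
By minimality there is a $\sigma\in H^0(K_X+mE)$ which does not lie in $H^0(K_X+(m-1)E)$. Put
$f=\sigma/\omega$. For some component $v$ of $E$ we have $\ord_v\sigma\leq-(m-1)A(v)-1$, that is,
$v(f)\leq -mA(v)$. If instead $v$ is a valuation with $A(v)\leq 0$, then $v(E)=0$, so that
$\ord_v\sigma\geq 0$ and $v(f)>0$. Thus \eqref{l_monodromy} applies on any model $W$ on which $f$
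is a morphism. Its fibre $F$ satisfies $F\preceq(m+1)\mu^*E$.

Apply \eqref{c_round} to $D=D_t/\ep_d$, with $j=d$, and put $\lambda=\prod\lambda_i$. Then
$\lambda E/\ep_d\preceq D^+$. Scaling an approximation of $D^+$, we may assume that $W$ carries a
semiample and big $\Q$-divisor $L$ with $\ep_n(L)\geq 1$ and $\mu_*L\preceq 2n!\,D^+$.

Let $W\to S$ be the Stein factorisation of $f$ and let $G$ be a very general fibre, so that
$F\equiv lG$ for some $l$. The variety $G$ carries a non-zero holomorphic top form and
$\ep_{n-1}(L|_G)\geq 1$. By \eqref{t_rank},
\[
r(F)\lesssim l\vol(K_G+L|_G).
\]
By (2) of \eqref{t_positive} there is a nef divisor $M'$ on a model of $W$, whose pushforward to
$W$ is $\preceq K_{W/S}+L+G\preceq K_W+L+3F$, and such that
$2M'^{n-1}\cdot G\geq\vol(K_G+L|_G)$. As $K_X\preceq E$, we have
$\mu_*(M'+\lambda F)\preceq C_1D^+$, where $C_1\lesssim 1$. Hence
\[
\lambda\,r(F)\lesssim(M'+\lambda F)^n\lesssim\vol(D^+).
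\]
Combining this with \eqref{l_monodromy} and \eqref{c_round},
\[
\frac 1{\ep_d\log(1/\ep_d)}\lesssim\prod_{i=1}^d\frac{\ep_i}{\ep_d}\,
\prod_{i=d}^{n-1}\lambda_i^{i-1}.
\]
Now divide by $\ep_1/\ep_d$. What remains of the first product is
$\prod_{i=2}^{d-1}(\ep_i/\ep_{i+1})^{i-1}$. By (2) of \eqref{l_minima} we have
$\ep_i/\ep_{i+1}\lesssim 1/\delta_{n-i}$, and $\lambda_i$ obeys the same bound. There are
$O(n^2)$ factors, so the implied constant is still of the permitted size.
\end{proof}

\begin{proof}[Proof of \eqref{t_width}]
Put $a_k=\log(1/\delta_k)$, and let $p(n)$ stand for a polynomial with absolute coefficients,
which may change from line to line. We may assume that $d\geq 1$. Put
$y=\max(0,\log(1/\ep_1))$. By (2) of \eqref{l_minima},
\[
\log(1/\ep_d)\leq p(n)+y+\sum_{i=1}^{n-1}a_{n-i}.\tag{$\dagger$}
\]
If $y>1$, then \eqref{p_recursion} says that
\[
y\leq p(n)+\log\log(1/\ep_d)+\sum_{i=2}^{n-1}(i-1)a_{n-i}.
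\]
As $\log s\leq s/2+1$, we first get $y\leq p(n)+\sum_{i\geq 1}(2i-1)a_{n-i}$. Since
$w(E)\geq\ep_1/2$, the number $a_n$ obeys a bound of the same form. In particular $\delta_n>0$,
which completes the induction. Also $a_n=O(4^n)$ and $y=O(4^n)$, since
$\sum(2i-1)4^{-i}<1$.

It now follows from $(\dagger)$ that $\log\log(1/\ep_d)=O(n)$ when $y>1$. Hence
\[
a_n\leq p(n)+\sum_{i=2}^{n-1}(i-1)a_{n-i}.
\]
The sequence for which equality holds has generating function
\[
\Bigl(1-\frac{z^2}{(1-z)^2}\Bigr)^{-1}\sum_{n\geq 1} p(n)z^n
=\frac{(1-z)^2}{1-2z}\sum_{n\geq 1} p(n)z^n.
\]
Its only singularity in the open unit disc is a simple pole at $1/2$, so that $a_n=O(2^n)$.
Then $y\leq a_n+1$, since $w(E)\leq\ep_1$, and $(\dagger)$ gives $\log(1/\ep_d)\leq O(2^n)$. We
conclude by (3) of \eqref{l_minima}.
\end{proof}

\section{Proof of \eqref{t_main}}\label{s_proof}

\begin{proof}[Proof of \eqref{t_main}]
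Let $U$ be the complement of the zero section in the total space of $K_X$. Let $\xi$ be the
tautological $n$-form and put $\omega=d\xi$. Locally $\xi=y\,dx_1\wedge\dots\wedge dx_n$ and
$\omega=dy\wedge dx_1\wedge\dots\wedge dx_n$. The associated $\mathbb{P}^1$-bundle is a good
compactification, with $E=\{y=0\}$ and $E^-=\{y=\infty\}$, and
\[
\cR_m=\bigoplus_{k=0}^mH^0(X,kK_X)\,\xi^{-k}.
\]
If $0\neq s\in H^0(X,kK_X)$ with $k>0$, then $g=s\xi^{-k}$ shows that $(U,\omega)$ is admissible.

Let $\mathbb{K}$ be the field of fractions of the canonical ring. By \eqref{t_width}, applied in
dimension $n+1$, it is generated by non-zero homogeneous elements $s_i$ of positive degrees
$k_i\leq m_0$, where $m_0$ is an integer with $\log m_0=O(2^n)$. A root of unity which acts
trivially on the $s_i$ acts trivially on $\mathbb{K}$. So the greatest common divisor of the $k_i$
is $b$, and $b\leq m_0$. Every multiple of $b$ which is at least $m_0^2$ is a sum of $k_i$'s, and
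so it is the degree of a non-zero pluricanonical form.

Pick non-zero forms $s$ and $s'$, of degrees $k$ and $k+b\leq 3m_0^2$. Let $\mathbb{K}_0$ be the
field of fractions of degree zero, which is the function field of the base of the Iitaka
fibration. Then $\mathbb{K}=\mathbb{K}_0(s'/s)$ and $s'/s$ is transcendental over
$\mathbb{K}_0$. Hence $\mathbb{K}_0$ is generated by the elements $s_i(s/s')^{k_i/b}$. Each of
these is a ratio of two forms of the same degree, which is at most $3m_0^3$. So it is a ratio of
two sections of $mK_X$, for every multiple $m\geq 4m_0^3$ of $b$.
\end{proof}

\begin{proof}[Proof of \eqref{c_sharp}]
By \eqref{t_main}, $m_n\leq 2\cdot 2^{C2^n}$. Let $s_0=2$, $s_1=3$, $s_2=7,\dots$ be Sylvester's
sequence. By \cite{ETW2}, for $n\geq 2$ there is a terminal $n$-fold whose canonical divisor is
torsion of order $(s_{n-1}-1)(2s_{n-1}-3)>2^{2^{n-1}}$. A resolution of it has no pluricanonical
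forms of smaller positive degree.
\end{proof}

\begin{proof}[Proof of \eqref{c_general}]
All large multiples of a big Cartier divisor have sections, so that $b=1$.
\end{proof}

\begin{proof}[Proof of \eqref{c_cy}]
We may assume that $n\geq 2$, and that $X$ has a holomorphic $n$-form $\omega\neq 0$ whose zero
locus $N$ has simple normal crossings. Then $(X\setminus N,\omega)$ is admissible and
$E\leq 2\dv\omega$, so that $d=0$ in the notation of \S\ref{s_width}. Thus $\ep_1(D_t)$ tends to
zero with $t$. Apply \eqref{c_round} to $D_t/\ep_1(D_t)$, with $j=1$. We get a divisor
$D^+\succeq K_X$ with $\ep_n(D^+)\geq 1$ and
\[
\vol(D^+)\lesssim\prod_{i=1}^{n-1}\delta_{n-i}^{-i}\leq 2^{O(2^n)}.
\]
Now apply \eqref{t_rank} to $2n!$ times an approximation of $D^+$.

If a kawamata log terminal variety has torsion canonical divisor of index $l$, then its index one
cover is canonical, and the Galois group acts faithfully on the top form of an equivariant
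resolution $X$. The group preserves $T(X)$, so that $l/(1+\log l)\leq r(X)$. This bounds the
index, and applied to the examples of \cite{ETW2} it shows that both bounds are optimal.
\end{proof}

\end{document}
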